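# Space-time chaos of colliding breathers in the FitzHugh–Nagumo system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the classical two-component FitzHugh–Nagumo system, with cubic nonlinearity, affine coupling and constant coefficients, has positive space-time topological entropy for an open set of parameters. On long bounded intervals its topological entropy grows at least linearly with the length. Both statements follow from a realisation theorem: every small, site-by-site perturbation of a lattice in space-time is, up to a prescribed error, the set of collision points of a train of breathing pulses. The proof is analytical. Near the drift bifurcation we reduce the PDE, in the $C^1$ sense and uniformly in the number of fronts, to a gas of self-propelled hard points. In this gas the breathing phases act as controls that steer each pulse to its next collision.

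## 1. Introduction

Simulations of reaction-diffusion systems often show disorder in both space and time. A precise meaning can be given to this: the number of distinguishable solutions on a space-time window should grow exponentially with the *area* of the window, so that the *space-time entropy* is positive [8]. This is much stronger than chaos of one localised structure, or than the existence of waves with irregular profiles. Those give exponential growth in one side length only.

We prove space-time chaos for the FitzHugh–Nagumo system

$$
\begin{aligned}
\partial_tU&=\varepsilon^2\partial_x^2U+U-U^3-\varepsilon(\alpha V+\gamma),\\
\tau\,\partial_tV&=\varepsilon^2\partial_x^2V+\varepsilon^2(U-V),
\end{aligned}\tag{1.1}
$$

where $x\in\mathbb R$ and $0<\varepsilon\ll1$. The ratio $\tau>0$ of the diffusion coefficients is arbitrary.

Chirilus-Bruckner, van Heijster and Rademacher [7] studied the extension of (1.1) to $N$ slow components and a nonlinear coupling function. They proved that a single front can move chaotically when $N=3$ and the coupling is quadratic, and they proposed interacting fronts as a further source of chaos. We show that interaction produces chaos already for $N=1$ with affine coupling, and that this chaos is extensive.

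### 1.1. Main results

Stationary fronts of (1.1) start to drift near $\alpha=2\sqrt2/(3\tau)$, $\gamma=0$. We unfold this point by

$$
\alpha=\frac{2\sqrt2}{3\tau}(1+\kappa^2),\qquad \gamma=\frac{4}{3\tau}\,G\kappa^3,\tag{1.2}
$$

and use the *particle variables*

$$
X=\frac x\Lambda,\quad \Lambda=\frac{3}{\sqrt2\,\kappa},\qquad \theta=\frac{4\kappa^2\varepsilon^2}{3\tau}\,t .\tag{1.3}
$$

Our solutions are infinite trains of pulses, in which $U\approx1$, on the background $U\approx-1$. Each pulse consists of two fronts. It breathes rapidly and collides alternately with its left and right neighbours. The reference pattern of collisions in the $(X,\theta)$-plane is

$$
\bar q^{\,n,k}=(nc_*T,\;kT),\qquad n,k\in\mathbb Z,\quad n+k\ \text{even},\qquad c_*=1/\sqrt6 .
$$

The exact statements are Theorems 4.1 and 4.2.

**Main Result 1.1.** *There are $T,r_0>0$ such that, for every $\tau>0$ and every accuracy $0<\varrho\le r_0/3$, the following holds on a non-empty open set of parameters $(\alpha,\gamma,\varepsilon)$.*

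- *(a) Arbitrary collision patterns. For any points $q^{n,k}$ with $|q^{n,k}-\bar q^{\,n,k}|\le r_0$, system (1.1) has a bounded solution on $\mathbb R^2$ in which, for all $(n,k)$, the pulses $n-1$ and $n$ meet at $q^{n,k}$ up to the error $\varrho$.*
- *(b) Space-time chaos. System (1.1) has positive space-time topological entropy.*
- *(c) Extensive chaos on bounded domains. On $[0,L]$, with periodic or Neumann boundary conditions, the topological entropy of (1.1) is at least $c_0L$ for all $L\ge L_0$, where $c_0>0$ does not depend on $L$.*

**Remark 1.2 (More components).** The result persists when further slow components are weakly coupled to $U$; see Remark 4.3. It therefore holds for every $N\ge1$ in the class of [7], including the three-component gas-discharge model of [5, 6].

### 1.2. Relation to previous work

The bifurcations of a single front for $N=2$ are analysed in [5, 6]. For two components, breathing interfaces go back to [16], the drift bifurcation is treated in [10], and the sharp interface limit is justified on finite time intervals in [1]. Reduced ODEs for two interacting fronts, and travelling breathers in such ODEs, appear in [13, 14]. The outcome of a collision of travelling breathers is known from numerical studies to depend on their phases [15]. Space-time disorder near the drift bifurcation has been observed in simulations in two space dimensions [11].

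Thus the ingredients of our solutions are familiar. We add a reduction that holds for any number of fronts and includes derivatives, and a mechanism that turns the phase dependence into entropy.

### 1.3. Related work on chaos in PDEs

Collet and Eckmann [8] defined the entropy per unit volume of parabolic systems and proved that it is finite. Positivity was proved by Zelik and Mielke [21] for a Swift–Hohenberg equation with space-time periodic forcing, and by Turaev and Zelik [18] for a Ginzburg–Landau equation with broken phase symmetry. Both constructions use arrays of weakly coupled localised structures that are chaotic on their own. In our solutions the chaos comes from strong collisions with changing partners.

Temporal chaos is known for reaction-diffusion systems designed for this purpose [19] and, by a computer-assisted proof, for the Kuramoto–Sivashinsky equation [20]. For FitzHugh–Nagumo, complicated *spatial* dynamics of travelling waves is classical [9]. We are not aware of an earlier proof of positive space-time entropy for this system, nor of positive entropy on a bounded interval.

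We borrow three ideas. Choosing a rapidly rotating phase at will is the principle of the anti-integrable limit [2]. Using symbolic choices to control neutral directions underlies blenders [3] and the control of drift in [18]. The $C^1$ approximation of steep repulsion by hard collisions was developed for Hamiltonian systems in [17].

### 1.4. Outline and approach

The proof takes three limits. In §2, the limit $\varepsilon\to0$ gives delay equations for the fronts, and $\kappa\to0$ turns these into the *hard-point system*

$$
\dot X_i=v_i,\qquad \dot v_i=f_i(v_i):=v_i-v_i^3+(-1)^iG,\qquad X_i\le X_{i+1},\tag{1.4}
$$

in which colliding neighbours exchange velocities. In §3 we let $G\to\infty$. Each pulse then breathes many times between two collisions, so a tiny change of the phases at one collision selects the phases at the next. In §4 we use this freedom inductively. Appendix A contains the sharp interface estimates.

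### 1.5. Notation, definitions, conventions

The slow time is $s=\varepsilon^2t/\tau$, so $\theta=\frac43\kappa^2s$. For functions of time, a prime denotes $d/ds$ and a dot denotes $d/d\theta$. We put $H(z)=\tanh(z/\sqrt2)$. Products of spaces carry the maximum norm.

**Definition 1 (Multi-front solutions).** Given Lipschitz curves $a_i(s)$, $i\in\mathbb Z$, with gaps $\ell_i=a_{i+1}-a_i\ge4$, let $\chi=(-1)^i$ on $(a_i,a_{i+1})$. A bounded solution of (1.1) is a *multi-front solution* with fronts $a_i$ if $|U-\chi|\le1/4$ at distance at least $\sqrt\varepsilon$ from the fronts. We write $X_i=a_i/\Lambda$. *Pulse $n$* consists of the fronts $2n$ and $2n+1$.

**Definition 2 (Space-time entropy).** Let $N(\varrho,R)$ be the largest number of bounded solutions on $\mathbb R^2$ that differ pairwise by at least $\varrho$ somewhere in $[0,R]^2$. The space-time entropy is

$$h_{\rm st}=\lim_{\varrho\to0}\liminf_{R\to\infty}R^{-2}\log N(\varrho,R).$$

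We set $D=\log^2(1/\kappa)$. The symbol $\tilde O(\kappa^m)$ means $O(\kappa^mD^j)$ for some fixed $j$, and $O(\kappa^\infty)$ means $O(\kappa^m)$ for every $m$. Note that $e^{-D/4}=O(\kappa^\infty)$. **No constant depends on the number of fronts or on the elapsed time.**

## 2. Dynamics of multi-front solutions

### 2.1. Sharp interface reduction

Take positions $a_i^0$ with gaps larger than $4$, and velocities $|c_i^0|\le1$. Assume periodicity: $a^0_{i+4M}=a_i^0+L$ and $c^0_{i+4M}=c^0_i$. Define a fictitious past by $a_i(s)=a_i^0+c_i^0s$ for $s\le0$. For any continuation of these curves to $s\ge0$, the function

$$
V^\sharp(x,s)=\chi+\sum_j(-1)^j\Big[\int_0^\infty e^{-r}\operatorname{erf}\frac{x-a_j(s-r)}{2\sqrt r}\,dr-\operatorname{sgn}(x-a_j(s))\Big]
$$

solves $\partial_sV=\partial_x^2V-V+\chi$. We use the initial data

$$
U(x,0)=\chi+\sum_j(-1)^j\Big[H\Big(\frac{x-a_j^0}{\varepsilon}\Big)-\operatorname{sgn}(x-a_j^0)\Big],\qquad V(x,0)=V^\sharp(x,0).\tag{2.1}
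$$

A *variation* $\delta$ is a directional derivative with respect to $(a_i^0,c_i^0)_i$. We write

$$A=\frac{3\tau\alpha}{\sqrt2}=2(1+\kappa^2),\qquad g=\frac{3\tau\gamma}{\sqrt2}=\sqrt8\,G\kappa^3 .$$

**Proposition 2.1 (Law of motion).** *Fix $\tau$, let $\alpha,\gamma$ range over a bounded set, and let $\varepsilon$ be small. The solution with data (2.1) is a uniformly bounded multi-front solution for as long as all gaps remain at least $4$. Its fronts continue the fictitious past and are $C^1$ for $s\ge0$. Both $a_i$ and $a_i'$ are $C^1$ in the data, and*

$$
a_i'=(-1)^i\big(AV^\sharp(a_i,s)+g\big)+R_i,\qquad |R_i|\le C\sqrt\varepsilon,\quad |\delta R_i|\le C\sqrt\varepsilon\,\mathcal N,
$$

*where $\mathcal N(s)=\max_j\big(|\delta c_j^0|+\sup_{[0,s]}|\delta a_j|\big)$.*

*Proof.* See Appendix A. ∎

Written out, the law of motion is

$$
a_i'=AS_i+A\sum_{j\ne i}(-1)^{i-j}\operatorname{sgn}(j-i)\,I_{ij}+(-1)^ig+R_i,\tag{2.2}
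$$

where

$$
S_i=\int_0^\infty e^{-r}\operatorname{erf}\frac{a_i(s)-a_i(s-r)}{2\sqrt r}\,dr,\qquad
I_{ij}=\int_0^\infty e^{-r}\operatorname{erfc}\frac{\operatorname{sgn}(i-j)\,(a_i(s)-a_j(s-r))}{2\sqrt r}\,dr .
$$

### 2.2. Reduced equations near the drift bifurcation

The linear part of $S_i$ is $\mathcal K*a_i'$, where $\mathcal K(r)=\operatorname{erfc}\sqrt r$ and $*$ is convolution over the past in the time $s$. Put $\mathcal J(r)=\frac83\int_r^\infty\mathcal K$.

**Lemma 2.2 (Momentum of a front).** *There is a kernel $0\le\mathcal H(r)\le e^{-r}/\sqrt{\pi r}$ such that, for bounded $c$, the functions $p=\mathcal J*c$ and $F=c-2\mathcal K*c$ satisfy*

$$p'=\tfrac43F,\qquad c=p+F+\mathcal H*F .$$

*If $c$ is constant, then $p=c$ and $F=0$.*

*Proof.* With $w=\sqrt{1+\lambda}$, the Laplace transforms are $\hat{\mathcal K}=1/(w(w+1))$ and $\hat{\mathcal J}=4(1-2\hat{\mathcal K})/(3\lambda)$. The identities follow from

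$$
\frac1{1-2\hat{\mathcal K}}=\frac4{3\lambda}+1+\hat{\mathcal H},\qquad \hat{\mathcal H}=\frac23\int_0^\infty(e^{-y}-e^{-2y})e^{-wy}\,dy .
$$

The bound holds because $e^{-wy}$ is the transform of $y(4\pi r^3)^{-1/2}e^{-r-y^2/4r}$. ∎

Define

$$p_i=\mathcal J*a_i',\qquad v_i=\frac{p_i}{\sqrt8\,\kappa},\qquad u_i=\frac{e^{-\ell_i}}{3\kappa^2},$$

and note that $\dot X_i=a_i'/(\sqrt8\,\kappa)$. Lemma 2.2 becomes

$$
\dot X_i=v_i+\kappa^2(\dot v_i+\mathcal H*\dot v_i).\tag{2.3}
$$

We call a solution, together with a variation, *admissible up to $\theta^*$* if

$$
|\dot X_i|\le3,\qquad u_i\le5,\qquad|\delta X_i|+|\delta\dot X_i|\le\kappa^{-2}\tag{2.4}
$$

for all $i$, from the initial time until $\theta^*$. At the initial time, (2.4) is required for both one-sided velocities; otherwise $\dot X_i$ there means the velocity of the fictitious past.

To handle the memory, put $\theta_r=\theta-\frac43\kappa^2r$ and

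$$\phi^*(\theta)=\sup_{r\ge0}e^{-r/D}|\phi(\theta_r)| .$$

Then $(\phi^*)^*=\phi^*$, and $|\mathcal J*\phi|+|\mathcal H*\phi|\le C\phi^*$. We have no bound for $R_i'$, so we represent time translation by the difference quotient

$$\Delta\phi(\theta)=\kappa^{-20}\big(\phi(\theta)-\phi(\theta-\kappa^{20})\big).$$

**Lemma 2.3 (Reduced equations).** *Let $G$ be bounded, $\kappa$ small and $\varepsilon\le\kappa^{200}$. While a solution is admissible, the following holds.*

*(a) We have $\dot X_i=v_i+O(\kappa)$ and*

$$
\dot v_i=f_i(v_i)+\Lambda(1+\tilde O(\kappa))\,u_{i-1}-\Lambda(1+\tilde O(\kappa))\,u_i+O(\kappa).
$$

*(b) Let $(\xi_j,\eta_j)$ be a linear combination of $(\delta X_j,\delta v_j)$, $(1,0)$ and $(\Delta X_j,\Delta v_j)$, with bounded coefficients independent of $j$. If $\Delta$ occurs, let $\theta$ be at least $\kappa$ after the initial time.*

*If $\ell_{i-1},\ell_i\ge D$, then, with $m=1+\eta_i^*$,*

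$$
\dot\xi_i=\eta_i+O(\kappa)m,\qquad\dot\eta_i=(1-3v_i^2)\eta_i+O(\kappa)m .\tag{2.5}
$$

*If $\ell_i\le D\le\ell_{i-1},\ell_{i+1}$, put $\lambda=\Lambda(\xi_{i+1}-\xi_i)$ and $m=1+\eta_i^*+\eta_{i+1}^*+\lambda^*$. Then, for $j=i,i+1$,*

$$
\dot\xi_j=\eta_j+\tilde O(\kappa)m,\qquad\Lambda^{-1}\dot\eta_j=(-1)^{j-i}u_i\lambda+\tilde O(\kappa)m .\tag{2.6}
$$

*Proof.* (a) The profile of $V$ for a single interface moving with constant speed $c$ gives, for $\ell\ge0$,

$$
\int_0^\infty e^{-r}\operatorname{erfc}\frac{\ell+cr}{2\sqrt r}\,dr=\Big(1-\frac c{\sqrt{4+c^2}}\Big)e^{-\ell(c+\sqrt{4+c^2})/2}.
$$

All past velocities are $O(\kappa)$. Monotonicity of erfc therefore yields $I_{ij}=e^{-\ell+O(\kappa(1+\ell))}$, with $\ell=|a_i-a_j|$. By (2.4), the terms with $|i-j|\ge2$ sum to $O(\kappa^4)$. For neighbours,

$$I_{ij}=e^{-\ell}(1+\tilde O(\kappa))+O(\kappa^\infty)=O(\kappa^2).$$

Also $S_i=\mathcal K*a_i'+O(\kappa^3)$. Thus (2.2) gives $F_i:=a_i'-2\mathcal K*a_i'=O(\kappa^2)$, and $F_i$ vanishes in the fictitious past. By Lemma 2.2,

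$$
a_i'(s-r)=p_i(s)+O(\kappa^2(1+r)).\tag{2.7}
$$

Expanding erf to third order now gives

$$S_i-\mathcal K*a_i'=-\frac{\Gamma(5/2)}{12\sqrt\pi}\,p_i^3+O(\kappa^4)=-\frac{p_i^3}{16}+O(\kappa^4).$$

Hence

$$F_i=\kappa^2p_i-\tfrac18p_i^3+(-1)^ig+A(I_{i,i-1}-I_{i,i+1})+O(\kappa^4).$$

Part (a) follows, since $\dot v_i=F_i/(\sqrt8\,\kappa^3)$ and $2e^{-\ell_i}/(\sqrt8\,\kappa^3)=\Lambda u_i$.

(b) Call $\{i\}$, respectively $\{i,i+1\}$, the group. During the last $2D^2$ units of $s$, the gaps adjacent to the group exceed $D/2$. On this interval, the interactions with outside fronts are $O(\kappa^\infty)$, and so are their variations and difference quotients.

Consequently $(\xi,\eta)$ solves the linearisation of the remaining equations for $\dot v_j$, with residual $O(\kappa)$. For $\delta$ this follows from $\delta R_j=O(\kappa^{97})$, and for $(1,0)$ from translation invariance. For $\Delta$, the shift changes each $a_j$ by $O(\kappa^{19})$. The first-order Taylor remainder of erf with increment $y$ is at most $C|y|^{3/2}$. The remainders in (2.2) are thus $O(\kappa^{28})$, and they are divided by a multiple of $\kappa^{23}$.

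The linearisation involves the kernels

$$k_{jl}(r)=k_0(r)\,e^{-(a_j(s)-a_l(s-r))^2/4r},\qquad k_0(r)=e^{-r}/\sqrt{\pi r},$$

and reads

$$
\dot\eta_j=\int_0^\infty b_j(r)\,\dot\xi_j(\theta_r)\,dr-\frac{A\Lambda^2}{6\kappa^2}\int_0^\infty k_{jl}(r)\big(\xi_j(\theta)-\xi_l(\theta_r)\big)dr+O(\kappa).\tag{2.8}
$$

Here $b_j(r)=\kappa^{-2}\int_r^\infty(Ak_{jj}-2k_0)$, and $l$ is the partner of $j$. The second integral is absent for a single front. By (2.7), and since $\int rk_0=\frac12$ and $\int r^2k_0=\frac34$,

$$|b_j(r)|\le Ce^{-r/2},\qquad\int_0^\infty b_j=1-3v_j^2+O(\kappa).$$

All of $\xi,\dot\xi,\eta,\dot\eta$ are bounded by a power of $1/\kappa$, up to linear growth in the fictitious past. Therefore $r>D$ contributes $O(\kappa^\infty)$ to (2.8), and $r>D^2$ contributes $O(\kappa^\infty)$ to starred quantities. Moreover $\int k_{jl}=e^{-\ell_i}(1+\tilde O(\kappa))+O(\kappa^\infty)$. Replacing $\xi_l(\theta_r)$ by $\xi_l(\theta)$ shows that the second term of (2.8) equals

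$$(-1)^{j-i}\Lambda u_i\lambda\,(1+\tilde O(\kappa))+O(D\,\dot\xi^*)+O(\kappa),$$

where a quantity without index denotes the maximum over the group.

By (2.3), $(\dot\xi-\eta)^*\le C\kappa^2\dot\eta^*$. For a pair, (2.8) gives $\dot\eta^*\le CD\dot\xi^*+C\Lambda\lambda^*+O(\kappa)$. Together these imply $\dot\eta^*\le C\Lambda m$ and $\dot\xi^*\le Cm$, and (2.6) follows.

For a single front the same argument gives $\dot\eta^*\le Cm$. Then $\dot\xi_i(\theta_r)=\eta_i(\theta)+O(\kappa^2(1+r)e^{r/D})m$, and (2.5) follows. ∎

### 2.3. The hard-point limit

An orbit of finitely many particles in (1.4) is *regular* on a compact time interval if, on a slightly larger interval, it has finitely many collisions, each between two particles with different velocities. Disjoint pairs may collide simultaneously. Away from its own collision times, each particle of a regular orbit depends smoothly on the initial data.

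Variations cross a collision as follows. Decompose the incoming variation of the two particles uniquely as

$$
\delta X_j=\mu_0+\mu_1v_j,\qquad\delta v_j=\mu_1f_j(v_j)+\eta_j .\tag{2.9}
$$

The three parts are a space translation, a time translation, and a variation that fixes the collision point. So the outgoing variation is given by (2.9) with the two $v_j$ exchanged and the two $\eta_j$ exchanged.

**Proposition 2.4 (Hard-point limit in $C^1$).** *Fix $K,\varrho_1>0$. Fix also a compact family of regular four-particle orbits of (1.4) on intervals $[\theta_0,\theta_1]$, taken up to translations, with positive initial gaps and speeds at most $2$. The value of $G$ may vary in the family. Then the following holds for small $\kappa$ and $\varepsilon\le\kappa^{200}$.*

*Let a solution be admissible up to $\theta^*\in[\theta_0,\theta_1]$. Suppose that four consecutive fronts*

- *have at $\theta_0$ the positions and velocities of an orbit $X^{\rm hp}$ of the family;*
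- *satisfy $|\delta X_i|+(\delta\dot X_i)^*\le K$ at $\theta_0$;*
- *stay at $X$-distance at least $1$ from all other fronts on $[\theta_0,\theta^*]$.*

*Let $\delta X^{\rm hp}$ be the variation of $X^{\rm hp}$ with the same data as $\delta X$ at $\theta_0$. Then, for these fronts on $[\theta_0,\theta^*]$:*

*(i) the inequalities (2.4) are strict, and $|X_i-X_i^{\rm hp}|\le\varrho_1$;*

*(ii) at distance at least $\varrho_1$ from the collision times of $X_i^{\rm hp}$, the quantities $\dot X_i$, $\delta X_i$, $\delta\dot X_i$ are within $\varrho_1$ of their hard-point counterparts.*

*Proof.* By compactness it suffices to treat sequences with $\kappa\to0$ along which $G$, the data and their variations converge. We follow the finitely many collisions of the limiting orbit. All estimates are understood up to $\theta^*$.

**Free motion.** At $\theta_0$ we have $(\delta v_i)^*\le CK$, because $\delta v_i=\mathcal J*\delta\dot X_i$. While both gaps of front $i$ are at least $D$, Lemma 2.3(a), (2.5) and Gronwall's inequality keep $(\delta v_i)^*$ bounded. They also give convergence to the free motion in (1.4) and to its linearisation. Since $D/\Lambda\to0$, it remains to cross the short intervals on which one gap is below $D$. By regularity, the two adjacent gaps are then of order $\Lambda$.

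**Collision.** Label the two fronts $1,2$, and let their gap reach $D$ at $\theta_-$. Put $u=u_1$, $w=v_2-v_1$ and $\sigma=\Lambda\theta$. We have $w(\theta_-)=-w_0$, with $w_0$ bounded away from zero. By Lemma 2.3(a),

$$
u_\sigma=-u(w+O(\kappa)),\qquad w_\sigma=2u+\tilde O(\kappa),\qquad(v_1+v_2)_\sigma=\tilde O(\kappa).
$$

Thus $w^2+4u=w_0^2+\tilde O(\kappa)$ for $\sigma$-times up to $D^2$. There are three stages.

1. Until $u=w_0^2/8$ we have $w\le-w_0/2$, so $u$ grows exponentially.
2. Next, $w_\sigma\ge w_0^2/9$ for as long as $u\ge w_0^2/16$. This stage lasts a bounded $\sigma$-time.
3. At its end $u_\sigma\le0$, which forces $w\ge w_0/2$. From then on $u$ decays exponentially.

So the gap returns to $D$ at a time $\theta_+$, after a $\sigma$-time $O(D)$, and

$$
u\le Ce^{-w_0|\sigma-\sigma_c|/3}\tag{2.10}
$$

for some $\sigma_c$. At $\theta_+$ we have $w=w_0+\tilde O(\kappa)$, so the velocities have been exchanged up to $\tilde O(\kappa)$. Throughout, $|v_j|\le2+o(1)$ and $u\le4+o(1)$.

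**Variation across the collision.** Choose $\mu_0,\mu_1$ such that

$$\xi_j=\delta X_j-\mu_0-\mu_1\Delta X_j$$

vanishes at $\theta_-$ for $j=1,2$, and put $\eta_j=\delta v_j-\mu_1\Delta v_j$. At $\theta_\pm$ we have $\Delta X_j=v_j+O(\kappa)$ and $\Delta v_j=f_j(v_j)+O(\kappa)$. Hence $\mu_0,\mu_1$ are bounded, and at $\theta_-$ this decomposition converges to (2.9).

By (2.5), $\eta_j$ and $\dot\xi_j$ are bounded during the last $D^2$ units of $s$ before $\theta_-$. So the quantity $m$ in (2.6) is $O(1)$ at $\theta_-$. With $\omega=\eta_2-\eta_1$, equation (2.6) gives

$$
\lambda_\sigma=\omega+\tilde O(\kappa)m,\qquad\omega_\sigma=-2u\lambda+\tilde O(\kappa)m,\qquad(\eta_1+\eta_2)_\sigma=\tilde O(\kappa)m .
$$

In the variables $\omega$ and $\lambda-(\sigma-\sigma_c)\omega$, the homogeneous system has coefficients $O(u(1+|\sigma-\sigma_c|)^2)$. Their integral is bounded, by (2.10). The evolution operator in the original variables is therefore $O(D^2)$. Variation of constants gives $\sup m\le\tilde O(1)+\tilde O(\kappa)\sup m$, so $m=\tilde O(1)$.

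It follows that

$$(w\omega-2u\lambda)_\sigma=\tilde O(\kappa).$$

Since $u=O(\kappa^\infty)$ at $\theta_\pm$, the sign of $\omega$ is reversed along with that of $w$. Thus $\eta_1$ and $\eta_2$ are exchanged up to $\tilde O(\kappa)$. Also $\xi_j(\theta_+)=\tilde O(\kappa)$. This is the rule stated after (2.9).

During the last $D^2$ units of $s$ before $\theta_+$, both $\eta_j$ and $\Delta v_j$ are bounded. So $(\delta v_j)^*(\theta_+)=O(1)$, and the free motion can be restarted.

Finally, (2.6) applied to $\Delta X_j$ gives $\Delta\dot X_j=O(\Lambda)$. Hence $|\delta X_j|+|\delta\dot X_j|=O(1/\kappa)$ during the collision, which completes the proof of (i). ∎

## 3. Travelling breathers in the hard-point system

In this section $h=1/G$ is small and $\hat\theta=\theta/h$.

### 3.1. Free flight

Write the two fronts of a pulse as $\bar X\mp hW$, with velocities $C\mp b$. Then (1.4) becomes

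$$
\frac{d\bar X}{d\hat\theta}=hC,\quad\frac{dC}{d\hat\theta}=h(C-C^3-3Cb^2),\quad\frac{dW}{d\hat\theta}=b,\quad\frac{db}{d\hat\theta}=-1+h(b-b^3-3C^2b).
$$

When $W=0$ the pulse *bounces*: $b$ jumps from $-B$ to $B>0$. The *bounce data* are the point $q=(\bar X,\theta)$ and the state $z=(c,B)$, where $c=|C|$. The sign $\pm$ of $C$ is recorded separately.

**Lemma 3.1 (Averaged flight).** *Let $\Psi^\nu(q,z)=(q+Q^\pm(z,\nu),Z(z,\nu))$ be the flow of*

$$
\frac d{d\nu}(\bar X,\theta,c,B)=2B\Big(\pm c,\ 1,\ c(1-c^2-B^2),\ B\big(\tfrac13-c^2-\tfrac15B^2\big)\Big).\tag{3.1}
$$

*For bounded $\nu$ of either sign, the map that advances the data by $\lfloor\nu/h\rfloor$ bounces equals $\Psi^\nu+O(h)$ in $C^1$, along orbits that stay in a compact subset of $\{c,B>0\}$.*

*Proof.* For $h=0$, the variable $b$ decreases at unit rate from $B$ to $-B$, and $W=(B^2-b^2)/2$. The return to $W=0$ is transversal, so the one-bounce map is smooth in $(q,z,h)$ up to $h=0$. Integrating the equations for $C$ and $b^2/2+W$ over one arc gives the increments

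$$2Bh\,C(1-C^2-B^2)+O(h^2),\qquad 2Bh\big(\tfrac13B^2(1-3C^2)-\tfrac15B^4\big)+O(h^2).$$

The second is the increment of $B^2/2$. Thus the one-bounce map is an Euler step of size $h$ for (3.1), up to $h^2$ times a smooth function. The discrete Gronwall inequality, applied to this map and its derivative, proves the claim. ∎

The equations for $z$ have the equilibrium

$$z_*=(c_*,B_*),\qquad c_*^2=\tfrac16,\quad B_*^2=\tfrac56,$$

which represents a travelling breather. In the time $\theta$ and the variables $(\delta c/c_*,\delta B/B_*)$, the linearisation at $z_*$ is

$$-\frac13\begin{pmatrix}1&5\\1&1\end{pmatrix}.$$

Its eigenvalues are $\lambda_\pm=(-1\pm\sqrt5)/3$, with eigenvectors $(1,\mp1/\sqrt5)$. Let $\zeta^u,\zeta^s$ be the corresponding coordinates of $\delta z$, normalised so that $\delta c=\zeta^u+\zeta^s$. We use the norm $|\delta z|=|\zeta^u|+|\zeta^s|$. The energy $E=c^2+B^2$ satisfies $\dot c=c(1-E)$, so

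$$
-c_*\,\delta E=\lambda_+\zeta^u+\lambda_-\zeta^s .\tag{3.2}
$$

### 3.2. Collision of two breathers

Let $\mathcal O(q,z_1,z_2,y)$ be the four-particle orbit in which a right-moving pulse bounces with data $(q-hy/2,z_1)$, and a left-moving pulse bounces with data $(q+hy/2,z_2)$. The vector $y\in\mathbb R^2$ encodes the two breathing phases. Put $y_*=\big((1+\sqrt5)/3,\,0\big)$.

**Lemma 3.2 (Collision map).** *Fix a bounded $\theta$-interval around $q$. For $(z_1,z_2,y)$ near $(z_*,z_*,y_*)$ and small $h$, the orbit $\mathcal O$ is regular on this interval, its speeds are below $2$, and the two pulses touch exactly once. Their next bounces occur at $q+O(h)$, with states*

$$(z_1',z_2')=\mathcal C(z_1,z_2,y)+O(h)$$

*and reversed directions. Both errors are in $C^1$. The map $\mathcal C$ is smooth, and $\mathcal C(z_*,z_*,y_*)=(z_*,z_*)$. For fixed $z_1,z_2$, it is a local diffeomorphism from the $y$-plane onto the surface*

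$$
c_2'-c_1'=c_1-c_2,\qquad E_1'+E_2'=E_1+E_2 .\tag{3.3}
$$

*Proof.* Magnify space and time by $1/h$ and set $h=0$. Suppose that the pulses touch on the arcs following the marked bounces, at a moment when $b=b_1$ and $b=b_2$. Then

$$
y=\Big(\sum_{j=1,2}\big[c_j(B_j-b_j)+\tfrac12(B_j^2-b_j^2)\big],\ \ (B_1-b_1)-(B_2-b_2)\Big).
$$

At $z_j=z_*$, $b_j=c_*$ this gives $y=y_*$. The Jacobian with respect to $(b_1,b_2)$ there has rows $(-2c_*,-2c_*)$ and $(-1,1)$, so it is invertible.

The inner fronts exchange their velocities $c_1+b_1$ and $-(c_2+b_2)$. Since $E=C^2+b^2+2W$ along an arc, we obtain (3.3), together with

$$
c_1'+c_2'=b_1+b_2,\qquad E_1'-E_1=\tfrac12\big((c_2+b_2)^2-(c_1+b_1)^2\big).
$$

These two expressions have independent gradients in $(b_1,b_2)$. At the reference values they give $z_j'=z_*$.

It remains to exclude other contacts. The reference orbit is symmetric under reflection of space, and of time, about the contact. At time $\sigma>0$ after the contact, the inner front of the left pulse has moved by

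$$-c_*\sigma+W(\sigma)-W(0).$$

Its arc starts with $b=-c_*$, so $W(\sigma)\le W(0)$ until $\sigma=2(B_*-c_*)$. Afterwards,

$$W(\sigma)-W(0)\le c_*^2/2<2c_*(B_*-c_*)\le c_*\sigma .$$

Hence the reference contact is unique, and it is transversal. These properties persist on bounded magnified intervals. Outside a large such interval, the distance between the centres exceeds the sum of the maximal half-widths, because the velocities $C$ keep their signs. Smoothness in $h$ follows from transversality. ∎

### 3.3. Steering and expansion

The next lemma shows that the two phases suffice to send both outgoing pulses to prescribed space-time points. The states $z$ are then not under our control, but they contract towards $z_*$. Put $\nu_*=T/(2B_*)$, so that $Q^\pm(z_*,\nu_*)=(\pm c_*T,T)$.

**Lemma 3.3 (Steering).** *Let $T$ be large. Near $(z_*,z_*,0,0)$ there are smooth functions $y^\sharp,\nu_1,\nu_2$ of $(z_1,z_2,e_1,e_2)$, with values $y_*,\nu_*,\nu_*$ at that point, such that $(z_1',z_2')=\mathcal C(z_1,z_2,y^\sharp)$ satisfies*

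$$
Q^-(z_1',\nu_1)=(-c_*T,T)+e_1,\qquad Q^+(z_2',\nu_2)=(c_*T,T)+e_2,
$$

$$
\max_j|Z(z_j',\nu_j)-z_*|\le\tfrac45\max_j|z_j-z_*|+C\max_j|e_j| .\tag{3.4}
$$

*Proof.* Let $L_j$ and $T_j$ be the prescribed length and duration of flight $j$. By Lemma 3.2, it suffices to solve (3.3) and $\int_0^{T_j}c\,d\theta=L_j$ for $z_1',z_2'$. Then $\nu_j=\int_0^{T_j}d\theta/(2B)$.

Linearise these four equations. As unknowns take the stable coordinate $m_j$ at departure and the unstable coordinate $n_j$ at arrival. By (3.2), up to coefficients of size $O(e^{-\lambda_+T})$, the equations are

$$
m_2-m_1=\delta c_1-\delta c_2,\qquad\lambda_-(m_1+m_2)=-c_*(\delta E_1+\delta E_2),\qquad\frac{n_j}{\lambda_+}+\frac{m_j}{|\lambda_-|}=\delta L_j-c_*\delta T_j .
$$

This system is uniquely solvable. Since $\lambda_+<|\lambda_-|$, it gives $|m_j|\le2\max_l|\delta z_l|$, and hence

$$|n_j|\le\frac{2\lambda_+}{|\lambda_-|}\max_l|\delta z_l|+C|\delta e_j|,\qquad\frac{2\lambda_+}{|\lambda_-|}=3-\sqrt5<\frac45 .$$

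The stable coordinate at arrival is $e^{\lambda_-T}m_j$. For large $T$, the implicit function theorem gives the claim. ∎

Now consider a row of collisions, indexed by every second integer $n$ modulo $2M$. The right-moving pulse from collision $n$ next meets the left-moving pulse from collision $n+2$. Put $(z'_{n,1},z'_{n,2})=\mathcal C(z_*,z_*,y_n)$. Let $\mathcal M$ be the derivative, at $y_n\equiv y_*$, of the map

$$
(y_n)_n\mapsto\big(Q^-(z'_{n+2,1},\nu_*)-Q^+(z'_{n,2},\nu_*)\big)_n .
$$

**Lemma 3.4 (Expansion).** *For large $T$, the operator $\mathcal M$ is invertible and $\|\mathcal M^{-1}\|\le1$, uniformly in $M$.*

*Proof.* The map from $\delta y_n$ to the two outgoing unstable coordinates $(\zeta^u_{n,1},\zeta^u_{n,2})$ is invertible. Indeed, if both vanish, then (3.2) and (3.3) force the stable coordinates to vanish too, and Lemma 3.2 gives $\delta y_n=0$.

By (3.1),

$$
\delta Q^\pm=\int_0^T\Big(\pm\Big(\delta c+\frac{c_*\delta B}{B_*}\Big),\frac{\delta B}{B_*}\Big)d\theta=\frac{e^{\lambda_+T}\zeta^u}{\lambda_+}\Big(\pm\Big(1-\frac1{\sqrt5}\Big),-\frac1{\sqrt5\,c_*}\Big)+O(|\delta z'|).
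$$

The two vectors on the right, for the two signs, are linearly independent. So $e^{-\lambda_+T}\mathcal M$ converges, uniformly in $M$, to a composition of a permutation and two block-diagonal operators with fixed invertible $2\times2$ blocks. ∎

We fix $T_0\ge20$ such that both lemmas hold for $T\ge T_0$. All neighbourhoods and constants can be chosen uniformly for $T\in[T_0,2T_0]$.

## 4. Space-time chaos

### 4.1. Generating arbitrary collision patterns

**Theorem 4.1 (Prescribed collisions).** *There is $r_0\in(0,\frac12]$ with the following property. For every $\tau>0$ and $\varrho\in(0,1)$ there are $G_1,\kappa_0>0$ such that the statements below hold whenever $\alpha,\gamma$ are given by (1.2) and*

$$
G_1<G<2G_1,\qquad0<\kappa<\kappa_0,\qquad0<\varepsilon<\kappa^{200}.\tag{4.1}
$$

*Let $T\in[T_0,2T_0]$, and let $q^{n,k}=(X^{n,k},\theta^{n,k})$, $n+k$ even, satisfy $|q^{n,k}-\bar q^{\,n,k}|\le r_0$. Then (1.1) has a multi-front solution on $\mathbb R^2$ such that, for every $(n,k)$, at time $\theta^{n,k}$*

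- *the four fronts of the pulses $n-1$ and $n$ lie within $X$-distance $\varrho$ of $X^{n,k}$;*
- *all other fronts have $X$-distance at least $2$ from $X^{n,k}$.*

*If $q^{n,k}-\bar q^{\,n,k}$ is $2M$-periodic in $n$, the solution can be chosen $2Mc_*T\Lambda$-periodic in $x$. If the array is also symmetric under $X\mapsto-X$, the solution can in addition be chosen even.*

*Proof.* We first treat a $2M$-periodic array with $q^{n,0}=\bar q^{\,n,0}$, and realise its rows $k\ge0$.

Let $K_0-1$ bound the $y$-derivative of the averaged flights that follow $\mathcal C(z_1,z_2,y)$, near the reference values. Put $K_1=3K_0$. Let $Y$ and $Y^+$ be the closed balls about $y_*$ of radii $r_Y$ and $2r_Y$. Let $\mathbf Y$ and $\mathbf Y^+$ be their $M$-fold products, indexed by the collisions of one row.

We choose small constants in the order $r_Y$, $r_1$, $r_0$, $1/G_1$. We then choose a large constant $K$, and finally $\kappa_0$. None of these choices depends on $k$ or $M$.

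**Step 1: the induction hypothesis.** At row $k$ we require

- a $C^1$ map $\iota_k$ from $\mathbf Y$ to the initial data $(a_i^0,c_i^0)_i$;
- $C^1$ functions $q_n,z_{n,1},z_{n,2}$ on $\mathbf Y$;
- constant times $\vartheta_n\in[(k-\frac12)T,(k-\frac12)T+h]$.

Here $n+k$ is even. For each $y\in\mathbf Y$, and each variation $\delta$ along a unit vector in $y$, we require the following.

- **(H1)** $|q_n-q^{n,k}|\le\sqrt h$, $\;|z_{n,j}-z_*|\le r_1$, and $|\delta q_n|,|\delta z_{n,j}|\le K_1h$.
- **(H2)** At $\vartheta_n$, the pulses $n-1,n$ of the PDE solution with data $\iota_k(y)$ have exactly the positions and velocities of $\mathcal O_n=\mathcal O(q_n,z_{n,1},z_{n,2},y_n)$. Moreover, $\vartheta_n$ is at least $h/10$ away from the bounces of $\mathcal O_n$.
- **(H3)** The solution is admissible up to $\max_n\vartheta_n$. At $\vartheta_n$, the fronts of the pulses $n-1,n$ satisfy $|\delta X_i|+(\delta\dot X_i)^*\le K$.

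Suitable times $\vartheta_n$ always exist when (H1) holds, even on $\mathbf Y^+$. By Lemma 3.1, each bounce time varies by at most $C(K_1+1)r_Yh\le h/10$ as $y$ varies. Successive bounces of a pulse are about $2B_*h>1.8h$ apart. So each of the two pulses excludes at most a length $0.3h$ from an interval of length $h$.

For $k=0$, take $q_n=\bar q^{\,n,0}$, $z_{n,j}=z_*$ and a common $\vartheta_n$. Start the PDE at this time, with the positions and velocities of the $\mathcal O_n$. By (2.2), the velocities and their variations jump only by $O(\kappa^2)$ in particle variables at the initial time. Thus (H1)–(H3) hold.

**Step 2: the hard-point prediction.** Assume the hypothesis at row $k$. A superscript $0$ denotes the value at the centre of $\mathbf Y$. Apply Lemma 3.3 to the states $z^0_{n,j}$ and the displacements $q^{n\mp1,k+1}-q_n^0$. These differ from $(\mp c_*T,T)$ by at most $2r_0+\sqrt h$. We obtain numbers $\nu_{n,j}$, and points $y_n^\sharp$ within $r_Y/2$ of $y_*$.

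Follow outgoing pulse $j$ of $\mathcal O_n$ freely for $\lfloor\nu_{n,j}/h\rfloor$ bounces. By (H1) and Lemmas 3.1 and 3.2, the resulting data are

$$
(\tilde q_{n,j},\tilde z_{n,j})=\Psi^{\nu_{n,j}}\big(q_n^0,\mathcal C_j(z^0_{n,1},z^0_{n,2},y_n)\big)+O(h)\qquad\text{in }C^1(\mathbf Y).
$$

Consider the mismatch $\Phi(y)_{n+1}=\tilde q_{n+2,1}-\tilde q_{n,2}$. By our choice of constants,

$$\Phi(y^\sharp)=O(h),\qquad\|\Phi'(y)-\mathcal M\|\le\tfrac12\quad\text{on }\mathbf Y .$$

By Lemma 3.4 and the contraction principle, the equation $\Phi(y)=h\tilde y$ has a unique solution $y=y(\tilde y)\in\mathbf Y$ for every $\tilde y\in\mathbf Y^+$. It satisfies

$$y(\tilde y)=y^\sharp+O(h),\qquad\|\partial y/\partial\tilde y\|\le2h .$$

For $y=y(\tilde y)$, the freely continued pulses $n$ and $n+1$ form the incoming part of

$$\mathcal O(\tilde q_{n+1},\tilde z_{n,2},\tilde z_{n+2,1},\tilde y_{n+1}),\qquad\tilde q_{n+1}=\tfrac12(\tilde q_{n,2}+\tilde q_{n+2,1}).$$

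As functions of $\tilde y$, these data satisfy (H1) for row $k+1$ with strict inequalities. Indeed, $\tilde q_{n+1}=q^{n+1,k+1}+O(h)$, and the derivatives are at most $2K_0h$. By (3.4), the distance of the states from $z_*$ is at most

$$\tfrac45r_1+C(2r_0+\sqrt h)+O(h)<r_1 .$$

Choose times $\vartheta_{n+1}$ for these predicted orbits as in Step 1, with a margin $h/8$ in place of $h/10$.

**Step 3: return to the PDE.** On $|\theta-kT|\le T/2+h$, the orbits $\mathcal O_n$ belong to a fixed compact family of regular orbits, up to translations. Each stays within $c_*T/2+1$ of the line $X=nc_*T$. Neighbouring orbits are therefore more than $6$ apart.

Let $\theta^*\le(k+\frac12)T+h$ be the largest time until which the solution is admissible and the clusters of four fronts remain at distance at least $1$ from each other. By (H2) and (H3), $\theta^*\ge\max_n\vartheta_n$. Proposition 2.4(i), applied to each cluster, shows that all these inequalities are strict at $\theta^*$. Hence $\theta^*=(k+\frac12)T+h$.

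Take the actual positions and velocities of the pulses $n,n+1$ at $\vartheta_{n+1}$. By Proposition 2.4(ii), they differ from the predicted ones by $o(1)$ in $C^1(\mathbf Y^+)$ as $\kappa\to0$. Continue them by the free hard-point dynamics to the bounces marked in Step 2. For fixed $h$ this is a smooth operation. It yields data

$$(q_{n+1},z_{n+1,1},z_{n+1,2},y'_{n+1})=(\tilde q_{n+1},\tilde z_{n,2},\tilde z_{n+2,1},\tilde y_{n+1})+o(1)\qquad\text{in }C^1(\mathbf Y^+).$$

In particular, $\tilde y\mapsto y'$ has an inverse on $\mathbf Y$ that is $C^1$-close to the identity. Composing it with $y(\tilde y)$ gives a map $j_k:\mathbf Y\to\mathbf Y$ with Lipschitz constant at most $3h$. Put $\iota_{k+1}=\iota_k\circ j_k$.

Conditions (H1) and (H2) now hold at row $k+1$. Admissibility is inherited, because $j_k$ shortens tangent vectors. It remains to check the bound in (H3). By Proposition 2.4(ii), the variations on $[\vartheta_{n+1}-h/20,\vartheta_{n+1}]$ are within $1$ of their hard-point counterparts. By (H1), the latter are bounded independently of $K$, and this bound determines our choice of $K$. Earlier times contribute $O(\kappa^\infty)$ to $(\delta\dot X_i)^*$. This closes the induction.

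**Step 4: conclusion.** The nested compact sets $j_0\circ\dots\circ j_k(\mathbf Y)$ shrink to one point. The corresponding solution follows the orbits $\mathcal O_n$ of every row. At $\theta^{n,k}$, the four fronts of $\mathcal O_n$ lie within $O(\sqrt h)$ of $X^{n,k}$. So both asserted properties hold if $G_1$ is large and $\kappa_0$ is small.

Reflection acts by $n\mapsto-n$, interchanges $z_1$ and $z_2$, and changes the sign of the second component of $y$. For a symmetric array, all choices above can be made equivariantly. The unique intersection point is then symmetric, and the solution is even.

Finally, approximate an arbitrary array by periodic arrays that agree with it on larger and larger boxes, and start the construction at even rows tending to $-\infty$. If the array is periodic, keep its period. The solutions are uniformly bounded, and their fronts are uniformly Lipschitz. Parabolic estimates and the Arzelà–Ascoli theorem give a limit with all the stated properties. ∎

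### 4.2. Positive entropy

**Theorem 4.2 (Space-time and extensive chaos).** *Take $\varrho\le r_0/3$ and parameters as in (4.1). Then*

$$h_{\rm st}\ge\frac{\log2}{2c_*T_0^2}\cdot\frac{4\kappa^2\varepsilon^2}{3\tau\Lambda}>0 .$$

*Moreover, there is $c_0>0$ such that, for all $L\ge2c_*T_0\Lambda$, the semiflow of (1.1) on $[0,L]$ with periodic or Neumann conditions has topological entropy at least $c_0L$.*

*Proof.* Choose $q^{n,k}=(nc_*T\pm r_0,kT)$, with independent signs. Suppose that two arrays differ at $(n,k)$. At time $kT$, consider the midpoint of pulse $n$ of the first solution. There $U\ge3/4$. For the second solution, this point lies outside all pulses, at $X$-distance at least $r_0$ from every front, so $U\le-3/4$. The two solutions thus differ by more than $1$ near $\bar q^{\,n,k}$.

For $T=T_0$ there is one lattice point per area $2c_*T_0^2$. Converting units by (1.3) gives the first claim.

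For periodic conditions, write $L=2Mc_*T\Lambda$ with $M\ge1$ and $T\in[T_0,2T_0]$. There are then $M$ free signs per row. For Neumann conditions, write $L=Mc_*T\Lambda$ with $M\ge2$. Use symmetric $2M$-periodic arrays that are unperturbed for $n=0,M$. There are then $M-1$ free signs per two rows.

In both cases the solutions are uniformly bounded and defined for all times, so they lie in a compact invariant set. Counting separated orbits gives an entropy of at least $M\log2/(4T)$ per unit of $\theta$, and $M$ is comparable to $L$. ∎

The conditions (4.1) define a non-empty open set of $(\alpha,\gamma,\varepsilon)$. This proves Main Result 1.1.

**Remark 4.3 (Additional slow components).** Add components with $\tau_j\partial_tV_j=\varepsilon^2(d_j^2\partial_x^2V_j+U-V_j)$ and zero initial data. Add $\beta\mathcal F(\vec V)$ to the coupling $\alpha V+\gamma$, where $\mathcal F$ is a fixed smooth function. The bounds for $V$ and $\delta V$ in Appendix A hold for each $V_j$. The new term therefore contributes $O(\beta)$ to $R_i$ and $O(\beta\mathcal N)$ to $\delta R_i$. Both theorems remain valid for $|\beta|<\kappa^{100}$.

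## 5. Discussion

### 5.1. Summary

Near the drift bifurcation, the fronts of (1.1) acquire inertia and rebound elastically. The asymmetry $\gamma$ binds them into breathing pairs. Three properties of these breathers produce space-time chaos. Their phases control a collision (Lemma 3.2). The variables that are not controlled contract (Lemma 3.3). The phases at the next collision depend expansively on the present ones (Lemma 3.4). Since the reduction holds in $C^1$, uniformly in the number of fronts, each error is corrected at the following collision and errors do not accumulate.

### 5.2. Outlook

The parameter region (4.1) is small, and we have not tried to optimise it. We also do not claim that the constructed solutions attract an open set of initial data. It remains open whether (1.1) has a physical invariant measure of positive space-time entropy. The one-parameter system (1.4) is a natural place to study this question.

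The reduction rests on a supercritical drift bifurcation and on exponential repulsion between fronts. We therefore expect similar results for other bistable systems with these features. Positive entropy per unit area in two space dimensions would need a new argument.

## Appendix A. Proof of Proposition 2.1

We use a modulation argument of the kind familiar from [4]. Weighted supremum norms make it local in space.

**Linear estimates.** Let $L^p_{\rm ul}$ denote the uniformly local Lebesgue spaces. By the heat kernel formula, $e^{s(\partial_x^2-1)}$ maps

$$
L^1_{\rm ul}\to C^{1/2},\qquad L^2_{\rm ul}\to C^1,\qquad L^\infty\to C^{3/2},\tag{A.1}
$$

each with norm at most $Ce^{-s}(1+s^{-3/4})$.

Let $\mathcal L=\partial_z^2+1-3H^2$, and put

$$\|\psi\|_0=\sup_z\frac{|\psi(z)|}{\cosh(z/4)},\qquad\|\psi\|_1=\|\psi\|_0+\|\psi_z\|_0 .$$

In this weighted space, the essential spectrum of $\mathcal L$ lies in $\operatorname{Re}\lambda\le-2+\frac1{16}$. The remaining spectrum consists of the simple eigenvalues $0$, with eigenfunction $H'$, and $-3/2$. Analytic semigroup theory [12, §§1.5, 5.4] therefore gives

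$$
\|e^{t\mathcal L}\psi\|_1\le Ce^{-t}\min\{\|\psi\|_1,(1+t^{-1/2})\|\psi\|_0\}\qquad\text{if }\langle\psi,H'\rangle=0,\tag{A.2}
$$

where $\langle\cdot,\cdot\rangle$ is the $L^2(dz)$ pairing.

The function $V(\cdot,0)$ is a sum of piecewise exponential profiles. It is bounded in $C^{1,1}$, and $\delta V(\cdot,0)$ is $O(\mathcal N)$ in $C^{0,1}$. For small $\varepsilon$, a fixed large square $\{|U|,|V|\le C_0\}$ is invariant, by the maximum principle. Hence $U$ and $\varepsilon U_x$ are bounded, and $V$ is bounded in $C^{3/2}$ by (A.1).

**Modulation.** Put $\psi_i(z,t)=(-1)^iU(a_i+\varepsilon z,t)-H(z)$. Initially, $\|\psi_i\|_1$ and $\|\delta\psi_i\|_1/\mathcal N$ are exponentially small in $1/\varepsilon$. We define $a_i$ by requiring $\langle\psi_i,H'\rangle$ to be constant in time. While $\|\psi_i\|_1$ is small, the implicit function theorem gives curves with the stated regularity.

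Write $\mathcal F_i(z)=(-1)^i(\alpha V+\gamma)(a_i+\varepsilon z)$. Then

$$
\partial_t\psi_i=\mathcal L\psi_i-3H\psi_i^2-\psi_i^3+\varepsilon\big[\tau^{-1}a_i'(H'+\partial_z\psi_i)-\mathcal F_i\big].\tag{A.3}
$$

Testing with $H'$ gives

$$
\tau^{-1}a_i'\Big(\frac{2\sqrt2}3+\langle\partial_z\psi_i,H'\rangle\Big)=\langle\mathcal F_i,H'\rangle+\varepsilon^{-1}\langle3H\psi_i^2+\psi_i^3,H'\rangle .\tag{A.4}
$$

**Estimates for the solution.** Assume that, on some time interval, all gaps are at least $4$ and all $\|\psi_i\|_1\le\varepsilon^{2/3}$. By (A.4), the speeds $a_i'$ are bounded.

Let $z_j=(x-a_j)/\varepsilon$ and $\rho=\min_j|z_j|$. Fix a small $\eta_0$, choose $\rho_0$ with $1-H(\rho_0)\le\eta_0/2$, and let $\Omega=\{\rho\ge\rho_0\}$. The constants $\chi\pm\eta_0$ are barriers in $\Omega$, so $|U-\chi|\le\eta_0$ there. Consequently $|\psi_i|\le2\eta_0$ for $|z|\le1/\varepsilon$, and

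$$\|3H\psi_i^2+\psi_i^3\|_0\le C\eta_0\|\psi_i\|_0+Ce^{-1/(4\varepsilon)} .$$

For small $\eta_0$, Duhamel's formula with (A.2) yields $\|\psi_i\|_1\le C\varepsilon$. This improves the assumed bound, which therefore persists as long as the gaps are at least $4$.

We next record a comparison estimate. Suppose that $\partial_tw=\varepsilon^2w_{xx}-mw+\varepsilon f$ in $\Omega$, with $m\ge3/2$, and that $|w|\le M_0e^{-\rho}$ on the parabolic boundary. Between the fronts $i$ and $i+1$, the function $M_0(e^{-z_i}+e^{z_{i+1}})+\varepsilon\sup|f|$ is a supersolution. Hence

$$
|w|\le2M_0e^{-\rho}+\varepsilon\sup|f| .\tag{A.5}
$$

Applied to $w=U-\chi$, this gives $|U-\chi|\le C(e^{-\rho}+\varepsilon)$. In particular we have a multi-front solution, and $U-\chi=O(\sqrt\varepsilon)$ in $L^2_{\rm ul}$. By (A.1),

$$
\|V-V^\sharp\|_{C^1}\le C\sqrt\varepsilon .\tag{A.6}
$$

Since $\int H'=2$, equation (A.4) gives $a_i'=(-1)^i(AV(a_i)+g)+O(\varepsilon)$. This proves the bound for $R_i$.

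**Estimates for the variation.** Put $\phi_i=\delta a_i$. Let $\mathcal W$ and $\mathcal V$ be the suprema, up to the present time, of $\max_i\|\delta\psi_i\|_1$ and $\|\delta V\|_{C^{1/2}}$. We have

$$
(\delta U)(a_i+\varepsilon z)=(-1)^i\big(\delta\psi_i-\varepsilon^{-1}\phi_i(H'+\partial_z\psi_i)\big).\tag{A.7}
$$

Use (A.7) for $\rho\le\rho_0$, and (A.5) with $m=3U^2-1$ in $\Omega$. This gives

$$
|\delta U|\le C(\varepsilon^{-1}\mathcal N+\mathcal W)e^{-\rho}+C\varepsilon\mathcal V .\tag{A.8}
$$

So $\|\delta U\|_{L^1_{\rm ul}}\le C(\mathcal N+\varepsilon\mathcal W+\varepsilon\mathcal V)$, and (A.1) gives $\mathcal V\le C(\mathcal N+\varepsilon\mathcal W)$.

Differentiating (A.4), and using the Hölder bounds for $\delta V$ and $V_x$, we find

$$
\delta a_i'=(-1)^iA\,(\delta V+\phi_iV_x)(a_i)+O(\sqrt\varepsilon\,\mathcal N+\mathcal W).\tag{A.9}
$$

Now differentiate (A.3). The bracket contributes $O(\varepsilon(\mathcal N+\mathcal W))$ in $\|\cdot\|_0$. The term $(6H\psi_i+3\psi_i^2)\delta\psi_i$ contributes $O(\eta_0\mathcal W)$ from $|z|\le1/\varepsilon$. By (A.7) and (A.8), it contributes $O(e^{-1/(4\varepsilon)}(\varepsilon^{-1}\mathcal N+\mathcal W))$ from the rest of the line. So (A.2) gives

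$$\mathcal W\le C\varepsilon\mathcal N .$$

It remains to compare $\delta V$ with $\delta V^\sharp$. Let $P=\delta U+\varepsilon^{-1}\sum_j(-1)^j\phi_jH'(z_j)$. By (A.7) and (A.8),

$$|P|\le C\mathcal N\min\{e^{\rho/4},\ \varepsilon^{-1}e^{-\rho}+\varepsilon\},\qquad\text{so}\qquad\|P\|_{L^1_{\rm ul}}\le C\varepsilon^{4/5}\mathcal N .$$

The difference $\delta V-\delta V^\sharp$ vanishes initially and solves the damped heat equation with source

$$P-\partial_x\sum_j(-1)^j\phi_j\big(H(z_j)-\operatorname{sgn}z_j\big).$$

The sum is $O(\sqrt\varepsilon\,\mathcal N)$ in $L^2_{\rm ul}$. By (A.1), $|\delta V-\delta V^\sharp|\le C\sqrt\varepsilon\,\mathcal N$. Inserting this and (A.6) into (A.9) proves the bound for $\delta R_i$. ∎
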